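\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Es}{E^{\mathrm{s}}}
\newcommand{\Eu}{E^{\mathrm{u}}}
\newcommand{\chim}{\chi_{-}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Mod}{Mod}

\title{Absence of Anosov flows on random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random 3-manifold carries no Anosov flow. This holds for random Heegaard splittings and for random mapping tori, in every genus $g\geq 2$. We also show that, among the Dehn surgeries on any hyperbolic knot in the 3-sphere, those that carry an Anosov flow have density zero. Both results rest on a transversality theorem: in a hyperbolic manifold with an Anosov flow with orientable foliations, every essential knot of rational genus less than $1/1000$ is isotopic to a closed transversal of the weak stable foliation.
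\end{abstract}

\maketitle

%-------------------------------------------------------
\section{Introduction}

An Anosov flow puts strong restrictions on the 3-manifold that carries it, and a basic problem of the subject is to decide which manifolds carry one (see the survey \cite{Pot}). The answer is classical for circle bundles and torus bundles \cite{Ghy,Pla}. For hyperbolic manifolds it has not been clear whether the known examples are the rule or the exception.

The main source of such examples is Goodman--Fried surgery on a periodic orbit \cite{Goo,Fri}. Fenley, Pinsky and Shannon \cite{FPS} recently proved that, for a flow with orientable foliations, every filling periodic orbit has hyperbolic complement. Each such orbit therefore gives infinitely many hyperbolic manifolds with Anosov flows. B\'eguin, Bonatti, Ma and Yu \cite{BBMY} found so many fibered examples that their monodromies realize every element of a finite index subgroup of $\mathrm{Sp}(2g,\Z)$. On the other hand, a hyperbolic manifold carries only finitely many Anosov flows up to orbit equivalence \cite{BC,GabLi}, and some carry none \cite{RSS,CD}. The arguments of \cite{RSS,CD} exclude all taut foliations, so they cannot apply to a fibered manifold.

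We determine what happens for a typical manifold. Let $S$ be a closed oriented surface of genus $g\geq2$, and let $\nu$ be a finitely supported probability measure on $\Mod(S)$ whose support generates it as a semigroup. Let $f_N$ be the product of $N$ independent samples of $\nu$. Following Dunfield and Thurston \cite{DT}, the \emph{random Heegaard splitting} is the union of two copies of a fixed handlebody glued by $f_N$. The \emph{random mapping torus} is the mapping torus of $f_N$. Our main result is the following.

\begin{theorem}\label{thm:random}
For every $g\geq 2$, the probability that the random Heegaard splitting carries an Anosov flow tends to $0$ as $N\to\infty$. The same is true of the random mapping torus.
\end{theorem}

No orientability is assumed of the invariant foliations. The statement about mapping tori is false in genus one. It does not conflict with \cite{BBMY}, where the monodromy is prescribed only up to the Torelli group.

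Goodman--Fried surgery uses a single line of slopes on the boundary of an orbit complement. Our second result says that in a knot complement the slopes giving Anosov flows are always sparse, however the flows are constructed.

\begin{theorem}\label{thm:surgery}
Let $J\subset S^3$ be a hyperbolic knot of genus $g$, and let $|a|\geq 1000(2g-1)$. If the $a/b$ surgery on $J$ is hyperbolic and carries an Anosov flow, then
\[
kb\equiv 2 \pmod a\qquad\text{for some integer $k$ with } |k|\leq 4g-2 .
\]
Consequently, among the roughly $T^2$ slopes with $|a|,|b|\leq T$, only $O(T\log T)$ give a manifold with an Anosov flow.
\end{theorem}

The surgeries on the figure-eight knot were studied by Yu \cite{Yu}, using a classification of the branched surfaces in its complement. The closest precedent for Theorem \ref{thm:surgery} is the work of Hu \cite{Hu}, who found congruences of this kind for taut foliations with zero Euler class that are \emph{assumed} to be transverse to the core of the surgery. The heart of this paper is a proof that, for an Anosov flow, this assumption is automatic. Rational Seifert surfaces are recalled in Section \ref{sec:prelim}.

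\begin{theorem}\label{thm:transverse}
Let $\phi$ be an Anosov flow with orientable foliations on a closed hyperbolic 3-manifold $M$, and let $K\subset M$ be a knot that is not null-homotopic. If $K$ has a rational Seifert surface $R$ of degree $n\geq -500\,\chi(R)$, then $K$ is isotopic to a closed transversal of the weak stable foliation.
\end{theorem}

What matters is that the constant depends neither on $M$ nor on $\phi$. We have not tried to optimize it. The infimum of $-\chi(R)/2n$ is the \emph{rational genus} of $K$. Calegari and Gordon \cite{CG} showed that essential knots of such small rational genus are cores of Margulis tubes, or cables of them.

The proof of Theorem \ref{thm:transverse} occupies Sections \ref{sec:discs} and \ref{sec:graph}. It borrows the high and low discs of Gabai's thin position \cite{Gab87}, and the idea of Gordon and Litherland \cite{GoLi} that many parallel arcs produce an annulus. Both also appear in \cite{CG}. For a foliation there is no global height function, and a maximum of $K$ may be blocked by its own translates, so that the process of pushing it down never ends. This is the difficulty met in normal form theory for laminations \cite{Bri}. We avoid it by counting the ways in which maxima can block each other.

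In Section \ref{sec:framings} we deduce that an Anosov flow imposes a parity condition on the framing of every knot of small rational genus, and we prove Theorem \ref{thm:surgery}. Finally, in Section \ref{sec:random} we show that a long random word contains high powers of Dehn twists whose cores violate this condition.

%-------------------------------------------------------
\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:random}, $M$ is a closed oriented hyperbolic 3-manifold and $\Gamma=\pi_1(M)$. The group $\Gamma$ is torsion free, and
\begin{equation}\label{eq:conj}
\gamma^{m}\text{ is not conjugate to }\gamma^{-m'}\quad\text{if }\gamma\neq 1\text{ and }m,m'>0,
\end{equation}
since a conjugating element would reverse the axis of $\gamma$ and fix a point on it.

Let $\phi$ be an Anosov flow on $M$, with generator $X$ and splitting $\Es\oplus\R X\oplus\Eu$. By structural stability we may take $\phi$ to be smooth, and then its weak stable foliation $\F$ is of class $C^1$. Since $M$ is oriented, $\Es$ is orientable along a loop exactly when $\Eu$ is. We call $\phi$ \emph{orientable} if these bundles are orientable. Otherwise $\phi$ lifts to an orientable flow on the orientation double cover of $\Es$.

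We use the following standard facts about an orientable flow \cite{Bar,Fen,Pot}. The leaves of $\F$ are $\pi_1$-injective, and all but countably many are planes. Each remaining leaf is an annulus around a periodic orbit with hyperbolic holonomy, and such an orbit can be pushed off to a closed transversal. The universal cover $\widetilde M$ is homeomorphic to $\R^3$, and the leaves of $\widetilde\F$ are properly embedded planes. The orbit space $\mathcal O$ of the lifted flow is a plane, on which $\widetilde\F$ induces an oriented foliation by lines.

We fix a co-orientation of $\F$ and use it to speak of \emph{up} and \emph{down}. Each leaf of $\widetilde\F$ separates $\widetilde M$ into an upper and a lower side. Two leaves need not be joined by a transversal, so the following observation is useful. Compare Zhao \cite{Zha}, who orders the fundamental groups of such manifolds.

\begin{lemma}\label{lem:order}
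If $\phi$ is orientable, the set of leaves of $\widetilde\F$ has a $\Gamma$-invariant total order such that $L<L'$ whenever an ascending transversal runs from $L$ to $L'$.
\end{lemma}

\begin{proof}
Regard the leaves as oriented lines in $\mathcal O$. Their forward ends are represented by disjoint proper rays, so they form a cyclically ordered set $E$, and $\Gamma$ preserves this cyclic order. Let $\widetilde E$ be the universal cover of $E$, a totally ordered set with an order preserving action of $\Z$.

The forward rays issuing from a transversal arc reach infinity in the order in which they leave the arc. With the appropriate orientation of $E$, the map $\mathcal O\to E$ therefore has local lifts to $\widetilde E$ that are constant on leaves and increase, by less than one turn, along ascending transversals. Two such lifts differ locally by an element of $\Z$. As $\mathcal O$ is simply connected there is a global lift, unique up to $\Z$. Pulling back the order of $\widetilde E$ gives the required order.
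\end{proof}

Let $K\subset M$ be an oriented knot, with exterior $M_K$.

\begin{definition}
A \emph{rational Seifert surface of degree $n\geq1$} is a properly embedded oriented surface $R\subset M_K$, without closed components, whose boundary consists of parallel and coherently oriented curves that together run $n$ times along $K$. For a framing $\lambda$ of $K$, seen as a curve on $\partial M_K$, we put $\lk(K,\lambda)=(\partial R\cdot\lambda)/n$.
\end{definition}

The number $\lk(K,\lambda)$ does not depend on $R$. It takes distinct values, differing by integers, on distinct framings, and it is an integer if $K$ is null-homologous. If $K$ is not null-homotopic, then by \eqref{eq:conj} no component of $R$ is a disc or an annulus. We write $\chim=-\chi(R)$. We often extend $R$ radially to $K$, so that $\partial R\to K$ is a covering of degree $n$, and near each point of $K$ the surface consists of $n$ \emph{sheets}.

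We need three classical results.

\begin{itemize}
\item \emph{Thurston's inequality} (\cite{Thu}; see \cite{Gab00} for general position in low regularity). Consider a co-oriented foliation without compact leaves on a compact oriented 3-manifold, meeting the boundary transversely in circles. Take its Euler class relative to an outward vector field tangent to the leaves. On a properly embedded oriented surface $R$ without discs or spheres, this class has absolute value at most $-\chi(R)$.

\item \emph{Gabai's theorem} \cite[Corollary 6.18]{Gab83}. The Thurston norm of a class in $H_2(M_K,\partial M_K;\R)$ is at most the $\ell^1$ norm of any singular relative cycle representing it.

\item \emph{Johnson's quadratic form} \cite{Joh}. Fix a trivialization of $TM$. A framed knot then determines a loop in $\mathrm{SO}(3)$, through the frames formed by its tangent and its framing. If $S\subset M$ is a closed oriented surface, there is a function $q\colon H_1(S;\Z/2)\to\Z/2$ with $q(x+y)=q(x)+q(y)+x\cdot y$ and the following property. For a simple closed curve $c\subset S$ framed by $S$, we have $q(c)=1$ exactly when the loop of $c$ is null-homotopic.
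\end{itemize}

An orientable Anosov flow trivializes $TM$ by $X$, $\Es$ and $\Eu$, and this is the trivialization we will always use.

%-------------------------------------------------------
\section{High and low discs}\label{sec:discs}

In this section and the next, $\phi$, $K$ and $R$ are as in Theorem \ref{thm:transverse}. Isotope $K$ into general position with the least possible number of tangencies with $\F$, say $j$ maxima and $j$ minima. We assume $j\geq1$ and work towards a contradiction. The two arcs of $K$ that descend from a maximum to the adjacent minima are its \emph{strands}.

Isotope $R$ so that all $n$ sheets hang down at each maximum and point up at each minimum. Put its interior in general position, so that its tangencies with $\F$ are centers and saddles. We choose them to lie on distinct leaves, all of which are planes. Then $\F$ induces an oriented singular foliation on $R$. It is transverse to $\partial R$ except at $2jn$ half-centers, which we call \emph{high} or \emph{low} according as they lie over a maximum or a minimum. By the Poincar\'e--Hopf formula,
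\begin{equation}\label{eq:index}
\#\{\text{saddles}\}-\#\{\text{centers}\}=jn+\chim .
\end{equation}

We make no attempt to remove the centers. We use two standard properties of the induced foliation (cf.\ \cite{CC}). First, a loop in a leaf that is null-homotopic in $R$ has trivial holonomy, because the leaves of $\F$ are $\pi_1$-injective. In particular no leaf spirals inside a disc. Second, a monotone family of compact leaves converges to a compact leaf, which is either regular or a union of separatrices of one saddle.

\begin{definition}
A \emph{disc at} a half-center $\sigma$ is a disc that is cut off from $R$ by a regular leaf and contains $\sigma$ but no other half-center. It is called high or low as $\sigma$ is.
\end{definition}

The discs at $\sigma$ are nested, and we denote their union by $\Delta_\sigma$. Since $R$ has no disc components, the sets $\Delta_\sigma$ are pairwise disjoint. The frontier of $\Delta_\sigma$ cannot be a regular leaf, so it passes through a saddle, which we call the \emph{terminal saddle} of $\sigma$. Note that a high disc may contain singularities, and need not stay above the leaf containing its boundary.

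\begin{lemma}\label{lem:cancel}
The arcs of $K$ covered by a high disc and by a low disc never overlap. No saddle is terminal for both a high and a low half-center.
\end{lemma}

\begin{proof}
Suppose two such arcs overlap. After shrinking the discs, we may assume that the arcs meet in one or both endpoints and nowhere else. The discs are disjoint in $R$, so we can slide $K$ across both of them. This replaces the two arcs by a path in a single leaf.

If the arcs met in one endpoint, the new path continues an ascending arc of $K$ and is followed by another. It can be tilted so as to ascend, and this removes two tangencies. If they met in both endpoints, then $K$ now lies in a leaf. Being essential, it is isotopic to the periodic orbit of this leaf, and hence to a closed transversal. Both conclusions contradict the choice of $K$.

Now suppose that a saddle is terminal for a high $\sigma$ and a low $\tau$. If one of the two frontiers passed twice through the saddle, the two frontiers would have the same endpoints. Some component of $\partial R$ would then contain only two half-centers, and so have degree one. This is impossible, since the components of $\partial R$ all have the same degree and there are at most $3\chim<n$ of them. Hence the closures of $\Delta_\sigma$ and $\Delta_\tau$ are discs sharing one separatrix. Sliding $K$ across their union gives the same contradiction as before.
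\end{proof}

A saddle has two upper and two lower sectors. By the lemma it is terminal for at most two half-centers, and if there are two they have the same type.

\begin{definition}
If $\sigma\neq\tau$ have the same terminal saddle, we join them by an arc running through $\Delta_\sigma$, the saddle and $\Delta_\tau$. This arc is a \emph{ridge}, high or low as $\sigma$ and $\tau$ are.

Cut $R$ along all the ridges. A resulting region is a \emph{good rectangle} if it is a disc with exactly two ridge sides and no half-centers other than the ends of these sides. A ridge is \emph{good} if it has good rectangles on both sides. A \emph{stack} is a maximal sequence of ridges in which consecutive ones bound a good rectangle.
\end{definition}

The other two sides of a good rectangle are strands, so one of its ridges is high and the other is low.

\begin{lemma}\label{lem:count}
There are at least $jn-19\chim$ good ridges, and at most $9\chim$ stacks.
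\end{lemma}

\begin{proof}
We first bound the number of terminal saddles. For each center, let $\Omega$ be the union of the discs that contain it and are bounded by regular closed leaves. Two such sets are equal or disjoint, and each contains one more center than saddles. By triviality of holonomy the frontier of $\Omega$ is not a regular leaf, so it consists of one or two loops at a saddle.

This saddle is not terminal. If there are two loops, none of its separatrices reaches $\partial R$. If there is one, it is null-homotopic, so arcs passing just above and just below the saddle are homotopic. Moreover the saddle is not on the frontier of a second set $\Omega'$. Otherwise it would have two null-homotopic loops, and a closed leaf near them would bound a disc containing both $\Omega$ and $\Omega'$. Thus the non-terminal saddles are at least as numerous as the centers. By \eqref{eq:index} there are at most $jn+\chim$ terminal saddles.

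Let $x_2$ be the number of ridges, and $x_1$ the number of half-centers that are not ends of ridges. Then $2x_2+x_1=2jn$ and $x_2+x_1\leq jn+\chim$, whence
\[
x_2\geq jn-\chim,\qquad x_1\leq 2\chim .
\]

Consider a region $Q$ with $d$ ridge sides, containing $d'$ of the $x_1$ unmatched half-centers. Give it the weight $\chi(Q)-d/2-d'$. The weights add up to $-\chim-x_1\geq-3\chim$. A good rectangle has weight $0$, and every other region has weight at most $-d/6$. The only case needing comment is a disc with $d=1$, and there $d'\geq1$ because the two ends of a ridge have the same type. So at most $18\chim$ sides of ridges do not face a good rectangle. This gives the first claim. Since $R$ has no annular components, no stack closes up. Each stack therefore accounts for two of these sides, which gives the second claim.
\end{proof}

From now on we work in $\widetilde M$, with the full preimages $\widetilde K$ and $\widetilde R$. Distinct saddles of $\widetilde R$ lie on distinct leaves. For a ridge $e$, let $L_e$ be the leaf through its saddle.

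\begin{lemma}\label{lem:persist}
Let $e$ be a good high ridge joining the maxima $p$ and $p'$. Let $L$ be the leaf through the terminal saddle of another sheet at $p$, and suppose $L<L_e$. Then $L$ crosses both strands of $p'$. Moreover, $e$ lies in a disc in $\widetilde R$ bounded by two arcs in $L$ and by the arcs of $\widetilde K$ that $L$ cuts off around $p$ and $p'$.
\end{lemma}

\begin{proof}
The good rectangle on either side of $e$ is bounded by $e$, a low ridge, a strand of $p$ and a strand of $p'$. By Lemma \ref{lem:cancel}, $L$ meets the strand of $p$ at a point between the high discs and the low discs of this rectangle. Follow the leaf of the induced foliation that starts at this point. It is regular, because the only saddle on $L$ is not in the rectangle. It cannot cross the frontiers of the high or low discs, cannot spiral, and cannot return to the side through which it entered. So it ends on the strand of $p'$. The two arcs obtained in this way cut out the required disc.
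\end{proof}

%-------------------------------------------------------
\section{The graph of ridges}\label{sec:graph}

Reversing the co-orientation if necessary, we assume that at least half of the good ridges are high. Let $G$ be the locally finite graph whose vertices are the maxima of $\widetilde K$ and whose edges are the good high ridges of $\widetilde R$. The group $\Gamma$ acts freely on it, with $j$ orbits of vertices and at least $(jn-19\chim)/2$ orbits of edges. We will show that the edges come in a few large parallel families.

Order the edges by applying Lemma \ref{lem:order} to the leaves $L_e$. Let $G_{>e}$ be the subgraph consisting of all the vertices and of the edges higher than $e$.

\begin{definition}
An edge $e$ is \emph{special} if its endpoints lie in different components of $G_{>e}$, and at least one of these two components is finite.
\end{definition}

\begin{lemma}\label{lem:special}
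There are at most $2j$ orbits of special edges.
\end{lemma}

\begin{proof}
For each special edge $e$, choose equivariantly the vertex set $C_e$ of a finite component as in the definition. Suppose $e>e'$. Then $C_e$ is connected in $G_{>e'}$, so it is contained in $C_{e'}$ or disjoint from it. Also $C_e\neq C_{e'}$, because $e$ is an edge of $G_{>e'}$ that leaves $C_e$.

It follows that a translate of $C_e$ that meets $C_e$ is equal to it, and so is the translate by the identity. Hence each $C_e$ injects into the set of $j$ maxima of $K$. Different orbits of special edges have different images, and any two images are nested or disjoint. A set with $j$ elements has fewer than $2j$ nonempty subsets in any such family.
\end{proof}

Each edge has two \emph{ends}, which are sheets at its endpoints. The ends at a vertex are cyclically ordered around $\widetilde K$, and a \emph{corner} is the sector between two consecutive ones. Sheets that are not ends of edges of $G$ are ignored. The \emph{front} of an edge is the side of $\widetilde R$ that faces up at its saddle, and the other side is its \emph{back}. Thus each end turns its front to one corner and its back to one corner.

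The next lemma is the main step. Informally, an edge whose front is enclosed can only lead to a finite cluster of maxima inside the enclosure.

\begin{lemma}\label{lem:enclose}
Let $\sigma$ be an end of an edge $e$ at a vertex $p$, and let $\kappa$ be the corner at its front. Suppose the other end $\sigma'$ bounding $\kappa$ is different from $\sigma$, and let $e'$ be its edge.
\begin{enumerate}
\item[(a)] If $e'\leq e$, then $e$ is special.
\item[(b)] Suppose $e'>e$ and $\sigma'$ turns its back to $\kappa$. Let $\tau'$ be the other end of $e'$, at the vertex $p'$, and let $\kappa'$ be the corner at its back. Suppose the other end $\tau$ bounding $\kappa'$ turns its front to $\kappa'$ and belongs to an edge $\leq e$. Then either $\sigma$ and $\tau$ are the two ends of $e$, or $e$ is special.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=L_e$, and let $U$ be its open upper side. In case (a), let $P=\{p\}$ and let $D$ be the sum of the closed discs at $\sigma$ and $\sigma'$ cut off by $L$. In case (b), let $P=\{p,p'\}$ and let $D$ be the sum of the closed discs at $\sigma$ and $\tau$ cut off by $L$ and the disc that Lemma \ref{lem:persist} provides for $e'$. Here the four ends $\sigma,\sigma',\tau,\tau'$ are distinct, even if $p=p'$.

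In both cases the arcs of $\widetilde K$ cancel in the boundary of $D$ modulo $2$, so $\partial D\subset L$. Adding a chain in the plane $L$ gives a compact cycle modulo $2$ in $\widetilde M\cong\R^3$. Color its complement black and white, so that the color changes across the cycle. One of the two colors occupies a bounded set. Inside $U$, the color changes exactly across $D$.

Say that $\kappa$ is black. In case (b) the corner $\kappa'$ is black too, since it is joined to $\kappa$ along the back of $e'$, in a leaf just below $L_{e'}$. All other corners at $P$ are then white. So is every end at $P$ that is not part of $D$.

Let $\rho$ be the other end of $e$, and $r$ its vertex. In case (b) we may assume $\rho\neq\tau$. In a leaf slightly above $L$, follow the front of $\sigma$ from $\kappa$ to the saddle of $e$, pass over the saddle, and follow the front of $\rho$ to a strand of $r$. This path lies in $U$ and does not cross $D$, so it is black. Hence $\rho$ is not one of the white ends at $P$. In case (a) we also have $\rho\neq\sigma'$. Indeed, the sheets are coherently oriented, so $\sigma$ and $\sigma'$ turn opposite sides of $\widetilde R$ to $\kappa$, and the front of $\sigma'$ would be white. Therefore $r\notin P$, and $r$ is black.

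An edge $f>e$ can be traced by a path that descends a strand to $L_f$, follows two separatrices, and ascends a strand. If this path starts in $U$, it stays in $U$. For otherwise its descending part would reach $L$, and we would have $f\leq e$. Except for the path of $e'$ in case (b), these paths meet $D$ only along the strands at $P$, and they leave these strands through white ends.

Consequently the component of $r$ in $G_{>e}$ is black and does not meet $P$, while the component of $p$ is white outside $P$. One of the two lies in a bounded set, and is therefore finite.
\end{proof}

\begin{proposition}\label{prop:pairs}
The unordered pairs of vertices that are joined by an edge of $G$ form at most $13j$ orbits. Here the two vertices are allowed to coincide.
\end{proposition}

\begin{proof}
All counts are modulo $\Gamma$. Call a corner \emph{regular} if it is bounded by ends of two different edges, the higher one turning its back to the corner and the lower one its front. We first count the backs that face irregular corners.

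At most $j$ corners have the same end on both sides. Among the others, let $I$ be the set of corners to which the higher edge turns its front, counting either edge as the higher in case of a tie. By Lemma \ref{lem:enclose}(a) each of them is the front corner of an end of a special edge, so $|I|\leq4j$. The remaining irregular corners are those with two backs. There are as many fronts as backs, so the number of these equals the number $d$ of corners with two fronts, and the latter all belong to $I$. Thus the number of backs facing irregular corners is at most
\[
j+(|I|-d)+2d\leq j+2|I|\leq 9j .
\]

Given a pair of adjacent vertices, let $e'$ be the lowest edge joining them. Except for at most $9j$ pairs, both backs of $e'$ face regular corners. Let $\sigma$ and $\tau$ be the other ends bounding these two corners. They belong to edges lower than $e'$. They are not the two ends of one edge, by the choice of $e'$. By Lemma \ref{lem:enclose}(b), the higher of their two edges is special. Each of $\sigma$ and $\tau$ determines $e'$, so this happens for at most $4j$ pairs.
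\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transverse}]
Suppose $j\geq1$. By Lemma \ref{lem:count} and Proposition \ref{prop:pairs}, some pair of vertices $p,p'$ is joined by at least
\[
\frac{jn-19\chim}{26j}\geq\frac{n-19\chim}{26}>18\chim
\]
edges. These project to distinct ridges of $R$, since $\Gamma$ is torsion free and acts freely on the vertices. Each of them lies in one of at most $9\chim$ stacks, and has its end at $p$ on one of the two sides of that stack. So two of them, $e$ and $e'$, lie in the same stack with their ends at $p$ on the same side.

The part of the stack between $e$ and $e'$ is a rectangle in $R$. Its other two sides lead from $e$ to $e'$ along $\partial R$, one with the boundary orientation and one against it. They project to loops in $K$ of degrees $m$ and $-m'$, with $m,m'>0$. The paths $e$ and $e'$ are homotopic in $M$ relative to their endpoints, because they have lifts with the same endpoints. So the rectangle shows that $[K]^{m}$ is conjugate to $[K]^{-m'}$ in $\Gamma$. This contradicts \eqref{eq:conj}. Hence $j=0$, and $K$ is a closed transversal.
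\end{proof}

%-------------------------------------------------------
\section{Framings}\label{sec:framings}

A closed transversal is framed by the direction of the flow. Thurston's inequality locates this framing.

\begin{proposition}\label{prop:framing}
Under the hypotheses of Theorem \ref{thm:transverse}, the knot $K$ has a framing $\lambda_\phi$ such that $|\partial R\cdot\lambda_\phi|\leq\chim$, and such that the loop in $\mathrm{SO}(3)$ determined by $(K,\lambda_\phi)$ is null-homotopic.
\end{proposition}

\begin{proof}
Isotope $K$ to be transverse to $\F$, and let $\lambda_\phi$ be the framing given by $X$. The tangent of $K$ is homotopic to a section of $\Eu$ through vectors transverse to $\F$. So the loop of frames is homotopic to a constant one.

The restriction of $\F$ to $M_K$ has no compact leaves, and it foliates $\partial M_K$ by meridians. Since $X$ is a nonvanishing section of $T\F$, the relative Euler class of this restriction on $R$ is, up to sign, the winding number along $\partial R$ of $X$ against the radial direction. This winding number is $\pm1$ on a meridian and $0$ on $\lambda_\phi$, so on $\partial R$ it equals $\pm\,\partial R\cdot\lambda_\phi$. Now apply Thurston's inequality.
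\end{proof}

We turn this into an obstruction that covers non-orientable flows as well.

\begin{definition}\label{def:tight}
A framed knot $(K,\lambda)$ is \emph{slender} if it has a rational Seifert surface of degree $n\geq1000\chim$, and $0<|\lk(K,\lambda)|<1/4$.
\end{definition}

A slender knot is not null-homologous, since $\lk(K,\lambda)$ is not an integer.

\begin{corollary}\label{cor:obstruction}
Let $\phi$ be an Anosov flow on $M$. Let $K$ be a simple closed curve on a closed oriented surface $S\subset M$, and suppose that it is slender with the framing $\lambda$ given by $S$. Then $\Es$ is orientable along $K$. If $\phi$ is orientable, then $q(K)=1$.
\end{corollary}

\begin{proof}
Suppose first that $\phi$ is orientable. Then $|\lk(K,\lambda_\phi)|\leq\chim/n\leq1/1000$. As $\lk(K,\lambda)-\lk(K,\lambda_\phi)$ is an integer, we get $\lambda=\lambda_\phi$. Thus $q(K)=1$ by Proposition \ref{prop:framing}.

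Now suppose that $\Es$ is not orientable along $K$, and pass to the orientation double cover. The preimage $K'$ of $K$ is connected. The preimage $R'$ of $R$ has the same degree $n$ and twice the Euler characteristic, so Proposition \ref{prop:framing} applies to it. The lifted framing $\lambda'$ satisfies $|\lk(K',\lambda')|=2|\lk(K,\lambda)|<1/2$. As before $\lambda'=\lambda_\phi$, so the loop of $(K',\lambda')$ is null-homotopic.

However, the deck transformation preserves the framed knot $(K',\lambda')$, and it changes the trivialization by the half-turn $\iota$ about $X$. So the loop consists of a path from some $A$ to $\iota A$, followed by the translate of this path by $\iota$. Either lift of $\iota$ to $\mathrm{SU}(2)$ has square $-1$. Hence the loop does not lift to a closed loop, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Let $\mu,\lambda$ be the meridian and longitude of $J$, let $s=a\mu+b\lambda$, and let $M$ be the surgered manifold. The core $K$ of the surgery generates $H_1(M)=\Z/a$, so it is not null-homotopic. A minimal Seifert surface $R$ of $J$ is a rational Seifert surface for $K$, with $n=|a|$ and $\chim=2g-1$.

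We claim that there is a class $\xi\in H_1(\partial M_K)$ with $|\xi\cdot s|=2$ and $|\xi\cdot\lambda|\leq4g-2$. If the flow is orientable, take $\xi=2\lambda_\phi$. If not, then $\Es$ is not orientable along $K$, since $K$ generates homology. In that case apply Proposition \ref{prop:framing} to the preimages of $K$ and $R$ in the orientation cover, and let $\xi$ be the projection of $\lambda_\phi$. Writing $\xi=\pm(k\mu+k'\lambda)$ with the appropriate sign gives $kb-k'a=2$ and $|k|\leq4g-2$.

For given $a$ and $k$, the congruence has at most two solutions $b$ modulo $a$. So each large $a$ contributes $O(T/|a|+1)$ slopes with $|b|\leq T$. The small values of $a$ contribute $O(T)$ slopes in all, and only finitely many surgeries are not hyperbolic. Summing over $|a|\leq T$ gives $O(T\log T)$.
\end{proof}

%-------------------------------------------------------
\section{Random manifolds}\label{sec:random}

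Write $f_N=h_N\cdots h_1$, where the \emph{letters} $h_i$ are independent with law $\nu$. Stack the mapping cylinders of the letters to obtain a product with \emph{levels} $S_0,\dots,S_N$, each identified with $S$. A class $y$ in $V=H_1(S;\R)$ on level $i-1$ is homologous to $h_iy$ on level $i$. We refer to this as \emph{transporting} the class. The manifold $M$ is obtained by gluing a handlebody to each end, or by gluing the ends together. In both models $M$ is hyperbolic with probability tending to $1$ \cite{Mah10,Mah11}.

Fix a norm on $V$ and a nonseparating simple closed curve $c\subset S$. Let $\Lambda_0\subset V$ be the Lagrangian subspace of classes that bound in the handlebody.

The support of $\nu$ generates a Zariski dense subgroup of $\mathrm{Sp}(V)$. The theory of random matrix products (\cite{GM}, \cite[Chapters 10 and 13]{BQ}) then gives the following two facts, and the same facts for the inverse letters.
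\begin{enumerate}
\item[(R1)] For each Lagrangian $\Lambda$, the law of $h_r\cdots h_1\Lambda$ converges as $r\to\infty$ to a measure that gives zero mass to every proper algebraic subset of the Lagrangian Grassmannian.
\item[(R2)] There is $\epsilon>0$ such that, uniformly in the Lagrangian $\Lambda$, with probability $1-O(e^{-\epsilon r})$ we have $\|h_r\cdots h_1y\|\geq e^{\epsilon r}\|y\|$ for all $y\in\Lambda$.
\end{enumerate}
For (R2), note that the least expansion of $h$ on $\Lambda$ is at least the expansion of volume on $\Lambda$ divided by $\|\wedge^{g-1}h\|$. Both quantities satisfy large deviation estimates, and their growth rates differ by the $g$-th Lyapunov exponent. This exponent is positive because the Lyapunov spectrum is simple.

\begin{lemma}\label{lem:split}
For every $\delta>0$ there is $C$ with the following property. Consider a level with $r$ letters below it and $r'$ letters above it, all independent, where $r$ and $r'$ are large enough. Let $A$ and $B$ be the transports to this level of $\Lambda_0$ from the bottom and from the top. Then, with probability at least $1-\delta$:
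\begin{enumerate}
\item $V=A\oplus B$, the two projections have norm at most $C$, and the decomposition $[c]=\alpha+\beta$ satisfies $|\alpha\cdot\beta|\geq1/C$;
\item transporting a class of $A$ down by $i\leq r$ levels, or a class of $B$ up by $i\leq r'$ levels, multiplies its norm by at most $Ce^{-\epsilon i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions $A\cap B=0$ and $\alpha\cdot\beta\neq0$ define a nonempty Zariski open set of pairs. The subspaces $A$ and $B$ are independent, so by (R1) and Fubini's theorem this set has full measure for their limiting law. Some relatively compact open subset of it has measure greater than $1-\delta/2$, and this gives (1).

The transport of $A$ down by $i$ levels is independent of the $i$ letters in between. So by (R2), the estimate in (2) holds for all $i\geq i_0$, with $C=1$, except with probability $O(e^{-\epsilon i_0})$. The same applies to $B$. Choose $i_0$ large, and enlarge $C$ to cover the values $i<i_0$.
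\end{proof}

Fix $\delta$ and the corresponding $C$. For an integer $k$ to be chosen, fix a word of some length $\ell$ in the support of $\nu$ that represents the power $T_c^k$ of the Dehn twist about $c$.

\begin{definition}
An integer $t\in[N/5,2N/5]$ is a \emph{site} if the letters $h_{t+1},\dots,h_{t+\ell}$ spell the chosen word. The site is \emph{good} if, after these $\ell$ letters are deleted, the conclusions of Lemma \ref{lem:split} hold at level $t$.

In the mapping torus, the word is \emph{closable} if those conclusions hold at both levels $0$ and $\lfloor N/2\rfloor$. Here the letters below and above each of these levels are read as far as the other one, going around the circle.
\end{definition}

For large $N$, the word is closable with probability at least $1-2\delta$. For a site $t$, let $K_t$ be the curve $c$ on level $t$, framed by that level.

\begin{lemma}\label{lem:slender}
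If $k$ is large enough in terms of $\delta$, then the following holds for all large $N$ and every good site $t$. In the Heegaard splitting, $K_t$ is slender. If the word is closable, then $K_t$ is slender in the mapping torus, and so are its lifts to the double cover induced by the fibration.
\end{lemma}

\begin{proof}
Choose a linear map $y\mapsto\hat y$ from $V$ to singular cycles representing the classes. For each letter $h$ in the support of $\nu$, choose a 2-chain in its mapping cylinder that joins $\hat y$ to $\widehat{hy}$ and depends linearly on $y$. For $y\in\Lambda_0$, choose linearly a chain in the handlebody bounded by $\hat y$. All these chains have $\ell^1$ norm $O(\|y\|)$.

Let $Y$ be the exterior of $c\times\{1/2\}$ in $S\times[0,1]$, with meridian $\mu$ and surface framing $\lambda$. The part of $M$ between levels $t$ and $t+\ell$ is obtained from $Y$ by filling along $s=\mu\pm k\lambda$. The core of this filling, framed by $\lambda$, is isotopic to $K_t$. The manifold $Y$ does not depend on $k$.

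Consider first the Heegaard splitting, and write $[c]=\alpha+\beta$ as in Lemma \ref{lem:split}. We build a relative cycle $z$ in the exterior of $K_t$. Join $\lambda$ to $\hat\alpha+\hat\beta$ on the bottom of $Y$. Transport $\alpha$ down to level $0$ and cap it off in the handlebody. Carry $\hat\beta$ vertically across $Y$, which creates the boundary $\pm(\beta\cdot c)\mu$ on the torus. Then transport $\beta$ from level $t+\ell$ up to level $N$, and cap it off.

By Lemma \ref{lem:split}(2), the norms of the transporting chains are bounded by a geometric series. Since $\beta\cdot c=\beta\cdot\alpha$, we obtain
\[
[\partial z]=\lambda+\theta\mu,\qquad 1/C\leq|\theta|\leq C_1,\qquad\|z\|_1\leq C_1,
\]
where $C_1$ is independent of $k$, $t$ and $N$. Thus $|\partial z\cdot s|\geq k/C-1$, while $|\partial z\cdot\lambda|=|\theta|$. Choose $k$ so that $k/C-1>2000\,C_1$.

Approximate $[z]$ by a rational class and clear denominators. By Gabai's theorem the resulting class has an embedded representative whose Thurston complexity is less than $1/1000$ of its intersection number with $s$. Remove any boundary curves that are trivial on the torus, join oppositely oriented ones by annuli, and discard closed components. This gives a rational Seifert surface with $n\geq1000\chim$. Moreover $|\lk(K_t,\lambda)|$ is as close as we like to $|\theta|/|\partial z\cdot s|$, which is positive and less than $1/2000$. So $K_t$ is slender.

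Now let $M'$ be the mapping torus or its double cover, and let $K$ be a lift of $K_t$ to $M'$. Build the same chain, starting from $K$, but without the two caps. It has two extra boundary classes, on lifts of level $0$, and their norms are $O(e^{-\epsilon N/5})$. We must fill these in.

Call the lifts of the levels $0$ and $\lfloor N/2\rfloor$ \emph{marked}, and let $y$ be a class on a marked level. Since the word is closable, we can split $y$ into two parts, and transport one down and the other up to the neighboring marked levels. This uses a chain of norm $O(\|y\|)$ and, for large $N$, leaves two classes of total norm at most $\|y\|/2$. Iterating and summing, we see that $\hat y$ bounds a chain of norm $O(\|y\|)$ in $M'$.

Where this chain passes through the $\ell$ cylinders containing $K$, we replace it by a relative chain in $Y$ with the same top and bottom. That increases the norm by a factor depending only on $k$. So the two extra classes can be filled in by a relative chain whose norm, and hence also whose boundary class on the torus, tends to $0$ as $N\to\infty$. The estimates above are strict, so they survive this correction.
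\end{proof}

It remains to find good sites in every homology class modulo $2$. For a nonzero $x\in H_1(S_0;\Z/2)$, say that a site $t$ has \emph{type} $x$ if $h_t\cdots h_1x=[c]$ modulo $2$.

\begin{lemma}\label{lem:types}
With probability at least $1-4^g\delta-o(1)$ as $N\to\infty$, there are good sites of every type.
\end{lemma}

\begin{proof}
Let $\pi>0$ be the probability that $\ell$ given consecutive letters spell the chosen word. The sequence $h_t\cdots h_1x$ is an irreducible Markov chain on the $4^g-1$ nonzero classes, and its stationary law is uniform. Apply the ergodic theorem to this chain, recorded together with the next $\ell$ letters. It shows that the number of sites of type $x$, divided by $N/5$, converges in probability to $\pi/(4^g-1)$.

Whether $t$ is a site is independent of the letters that decide whether it is good. So the expected number of sites that are not good is at most $\delta\pi(N/5+1)$. By Markov's inequality, there are fewer than $4^{-g}\pi N/5$ of them, except with probability $4^g\delta+o(1)$. They then cannot exhaust any type.
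\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
With probability at least $1-(4^g+2)\delta-o(1)$, the manifold $M$ is hyperbolic, there are good sites of every type, and in the mapping torus model the word is closable. We show that in this event $M$ carries no Anosov flow. Since $\delta$ is arbitrary, this proves the theorem.

Suppose that $\phi$ is an Anosov flow on $M$, and let $u\in H^1(M;\Z/2)$ be the obstruction to orienting $\Es$. If $u$ is nonzero on $S_0$, choose $x$ with $u(x)=1$ and a good site $t$ of type $x$. Then $K_t$ is slender by Lemma \ref{lem:slender}, and $\Es$ is not orientable along it. This contradicts Corollary \ref{cor:obstruction}.

So $u$ vanishes on $S_0$. In the Heegaard model this means that $u=0$, and we put $M'=M$. In the mapping torus model, $\phi$ lifts to an orientable flow on a manifold $M'$ that is either $M$ or the double cover induced by the fibration. Let $q$ be the quadratic form that the orientable flow defines on a lift of $S_0$ to $M'$.

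As $g\geq2$, there are independent classes $x_1,x_2$ with $x_1\cdot x_2=0$. Then $q(x_1+x_2)=q(x_1)+q(x_2)$, so $q$ vanishes on one of the three nonzero classes $x_1$, $x_2$, $x_1+x_2$. Call it $x$, and take a good site $t$ of type $x$. The product structure isotopes a lift of $K_t$, with its framing, to a curve in the class $x$ on the chosen lift of $S_0$. This curve is slender by Lemma \ref{lem:slender}, so $q(x)=1$ by Corollary \ref{cor:obstruction}. This contradiction completes the proof.
\end{proof}

\begin{remark}
The choice of $x$ is the step that fails in genus one. The torus has a quadratic form equal to $1$ on all three nonzero classes, and every torus bundle with hyperbolic monodromy carries its suspension flow.
\end{remark}

\end{document}
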